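\documentclass[reqno,12pt]{amsart}
\usepackage[left=1.2in,right=1.2in,top=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Special Lagrangian curvature equations with arbitrary phase]{A priori interior estimates for special Lagrangian curvature equations with arbitrary phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an interior bound on the total curvature of graphs of constant special Lagrangian curvature, in every dimension and every phase, and a curvature estimate outside an exceptional set of codimension one. This codimension is optimal. For supercritical phases that are not multiples of $\pi/2$ we obtain a universal bound for embedded hypersurfaces, with no assumption on their height, area or topology.
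\end{abstract}

\section{Introduction}\label{sec:intro}

The special Lagrangian curvature equation
\begin{equation}\label{eq:SLC}
\sum_{i=1}^n\arctan\kappa_i=\Theta
\end{equation}
prescribes a constant phase $\Theta$ for the principal curvatures $\kappa=(\kappa_1,\dots,\kappa_n)$ of a hypersurface $M$ in an $(n+1)$-manifold. Smith \cite{Smith} introduced it as the geometric counterpart of the special Lagrangian equation of Harvey-Lawson \cite{HL}, and proved a compactness theorem for $\Theta\ge\frac{(n-1)\pi}{2}$. The phase is called subcritical, critical or supercritical according as $|\Theta|$ is less than, equal to or greater than $\frac{(n-2)\pi}{2}$. Throughout, $n\geq2$.

Qiu-Zhou \cite{QZ} proved interior curvature estimates for graphs when the phase is critical or the graph is convex, following the Hessian estimates of Warren-Yuan \cite{WarrenYuan} and Wang-Yuan \cite{WangYuan}. They also proved a gradient estimate for all phases, and they expected the curvature estimate to fail in the other cases. Qiu-Tao \cite{QT} and Wu \cite{Wu} have since found smooth supercritical solutions in dimension two which are bounded in $C^1$ and have unbounded curvature. Qiu-Tao also constructed viscosity solutions whose gradient jumps, in a supercritical phase for $n=2$ and in a subcritical phase for $n=3$.

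It remains to decide what can be estimated when the pointwise estimate fails, and how large the set of failure can be. We answer this for smooth solutions in all phases. Put
\[
V:=\prod_{i=1}^n\sqrt{1+\kappa_i^2}.
\]
We call $\int_MV\,dA$ the total curvature. It is the volume of the Gauss lift $\Sigma=\{(X,\nu)\}$ of $M$, and it controls $\int_M|\kappa_{i_1}\cdots\kappa_{i_k}|\,dA$ for all $i_1<\dots<i_k$.

\begin{theorem}\label{thm:main}
Let $M\subset\R^{n+1}$ be the graph of a smooth function $u$ over $B_R\subset\R^n$ with $|u|\le L$. Suppose that $M$ satisfies \eqref{eq:SLC} for some constant $\Theta$. Then for $\rho<R$ we have
\begin{equation}\label{eq:total}
\int_{M\cap(B_\rho\times\R)}V\,dA\le C(n,R,\rho,L).
\end{equation}
Moreover, for every $\epsilon>0$ there are finitely many balls $B_{r_k}(x_k)$ with $\sum_kr_k^{\,n-1+\epsilon}\le\epsilon$ such that
\begin{equation}\label{eq:partial}
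|\kappa|\le C(n,R,\rho,L,\epsilon)\quad\text{on }B_\rho\setminus\bigcup_kB_{r_k}(x_k).
\end{equation}
The constants do not depend on $\Theta$.
\end{theorem}

The estimate \eqref{eq:partial} comes from the following description of all limits of bounded solutions.

\begin{theorem}\label{thm:compact}
Let $u_j$ be smooth solutions of \eqref{eq:SLC} over $B_R$, with constant phases $\Theta_j$ and $|u_j|\le L$. Then a subsequence converges locally uniformly to a locally Lipschitz function $u$ with the following properties.
\begin{enumerate}
\item There is a relatively closed set $S\subset B_R$ of Hausdorff dimension at most $n-1$ such that $u$ is analytic on $B_R\setminus S$ and $u_j\to u$ smoothly on compact subsets of $B_R\setminus S$.
\item $u_j\to u$ in $W^{2,1}_{loc}(B_R)$, and the densities of the total curvature converge in $L^1_{loc}(B_R)$.
\item Outside a set of Hausdorff dimension at most $n-2$, $u$ is differentiable and $Du$ is continuous.
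\end{enumerate}
\end{theorem}

The dimension $n-1$ is attained in every subcritical phase, see Section \ref{sec:examples}. By (2), the solutions with a gradient jump in \cite{QT} are not limits of smooth solutions.

In the supercritical range, which was left open in \cite{QZ}, much more is true. The hypersurface need not be a graph, and the constant depends on nothing but the phase and the ambient space.

\begin{theorem}\label{thm:universal}
Let $N$ be a Riemannian $(n+1)$-manifold, let $K\subset N$ be compact, and let
\[
\frac{(n-2)\pi}{2}<\Theta<\frac{n\pi}{2},\qquad\Theta\ne\frac{(n-1)\pi}{2}.
\]
Let $\Omega\subset N$ be an open set with smooth boundary $M$, and suppose that $M$ satisfies \eqref{eq:SLC} with respect to the outer normal. Then
\begin{equation}\label{eq:universal}
\int_{M\cap K}V\,dA\le C(N,K,\Theta).
\end{equation}
If the metric is analytic, then $\int_{M\cap K}V^{1+\epsilon}dA\le C$ for some $\epsilon=\epsilon(N,K,\Theta)>0$. If $N$ is closed, such hypersurfaces $M$ belong to finitely many diffeomorphism types.
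\end{theorem}

Thus in $\R^{n+1}$ the area of $M$ and the $L^{1+\epsilon}$ norm of its second fundamental form are bounded in every unit ball, in terms of $n$ and $\Theta$ alone. One may compare this with the compactness theorem of Choi-Schoen \cite{CS} for minimal surfaces, which assumes a genus bound and positive Ricci curvature.

In \cite{QZ} the bound \eqref{eq:total} is proved for $\kappa$ in the cone $\Gamma_{n-1}$, where $\sigma_1,\dots,\sigma_{n-1}$ are positive and can be estimated one after another. Below the critical phase there is no such positivity, and we replace it by cancellation. On a Lipschitz graph, the integral of a minor of the curvature against any polynomial in the gradient is at most a small multiple of the total curvature, plus a controlled constant. This holds for every Lipschitz graph (Theorem \ref{thm:cancel}). The equation is then used only through an inequality, so we obtain a more general statement.

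\begin{theorem}\label{thm:general}
Let $g$ be a smooth Riemannian metric on $\R^{n+1}$, let $\vartheta$ be a continuous function on its unit tangent bundle, and let $0<\delta\le\frac\pi2$. Let $M$ be the graph of $u\in C^2(B_R)$ with $|u|+|Du|\le\Lambda$, and suppose that
\begin{equation}\label{eq:almost}
\Big|\sum_{i=1}^n\arctan\kappa_i-\vartheta(X,\nu)\Big|\le\frac\pi2-\delta\quad\text{on }M.
\end{equation}
Then \eqref{eq:total} holds for $\rho<R$, with a constant depending only on $n,R,\rho,g,\Lambda,\delta$ and a modulus of continuity of $\vartheta$.
\end{theorem}

This is false for $\delta=0$. Several ingredients of our proofs are borrowed. Integrating by parts against a uniformly small function is the method of Chern-Levine-Nirenberg and Bedford-Taylor \cite{BT}, and it handles minors with constant coefficients. The new point in Theorem \ref{thm:cancel} is that the coefficients depend on the gradient, as they must for a curvature equation. We deal with this through the Lefschetz isomorphism, as in Rumin's complex \cite{Rumin}. Corollary \ref{cor:unique} is related to Fu's uniqueness theorem for integral Lagrangian cycles \cite{Fu}. Theorem \ref{thm:compact} uses Spolaor's extension \cite{Spolaor} of Almgren's regularity theorem. The first step towards Theorem \ref{thm:universal} is the blow-up argument of Smith \cite{Smith} combined with Yuan's Bernstein theorem \cite{Yuan}, and we claim no novelty for that step.

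Our results concern smooth solutions and their limits. We do not prove that an arbitrary viscosity solution of \eqref{eq:SLC} is smooth almost everywhere. We also do not know whether \eqref{eq:universal} holds for subcritical phases that are not multiples of $\pi/2$.

\section{Preliminary Lemmas}\label{sec:prelim}

Our convention is $\nabla_{e_i}\nu=\kappa_ie_i$ in a principal frame, and we put $\theta_i=\arctan\kappa_i$. For a graph, $\nu$ points downward. In the Euclidean metric this means $\nu=(Du,-1)/W$ with $W=\sqrt{1+|Du|^2}$.

Let $SN$ be the unit tangent bundle of $N$ with the Sasaki metric. Its contact form $\langle\nu,dX\rangle$ has kernel $\xi=\nu^\perp\oplus\nu^\perp$, the sum of a horizontal and a vertical part. We identify $\xi$ with $\nu^\perp\otimes\C$. A local orientation of $N$ orients $\nu^\perp$, and we choose the convention so that graphs carry the orientation of $\R^n$. Let $\Phi$ be the complex $n$-form on $SN$ given by the determinant of the orthogonal projections to $\xi$, and put
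\[
\Phi_\Theta:=\operatorname{Re}(e^{-i\Theta}\Phi).
\]
By Hadamard's inequality, $\Phi_\Theta$ has comass at most one.

The Gauss lift $\Sigma\subset SN$ is Legendrian. Its tangent space is spanned by the vectors $(1+i\kappa_k)e_k$. Hence
\begin{equation}\label{eq:lift}
d\Sigma=V\,dA,\qquad\Phi|_\Sigma=e^{i(\theta_1+\dots+\theta_n)}\,d\Sigma.
\end{equation}

\begin{defn}
An integral $n$-current $T$ is semicalibrated by $\Phi_\Theta$ if $\Phi_\Theta(\vec T)=1$ at $\|T\|$-almost every point.
\end{defn}

By \eqref{eq:lift}, the Gauss lift of a solution of \eqref{eq:SLC} is semicalibrated. We use two known facts about a semicalibrated cycle $T$; both are stated in the introduction of \cite{Spolaor}.

\begin{itemize}
\item[(F1)] The first variation of $T$ along a vector field $Z$ is, up to sign, $T(\iota_Zd\Phi_\Theta)$. So the mean curvature is a smooth function of the point and the tangent plane, and it is locally bounded uniformly in $\Theta$. The monotonicity formula and Allard's theorem apply \cite{Simon}. Regular pieces of $T$ obey Schauder estimates, and they are analytic if the metric is analytic \cite{Morrey}.
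\item[(F2)] Let $\Reg T$ be the set of points near which $T$ is a constant multiple of an embedded submanifold. Then $\Sing T=\spt T\setminus\Reg T$ has Hausdorff dimension at most $n-2$ \cite[Theorem 0.2]{Spolaor}.
\end{itemize}

\begin{lem}\label{lem:limit}
Let $T_j$ be the Gauss lifts of solutions with phases $\Theta_j\to\Theta$. Suppose that they have no boundary and locally bounded mass in an open subset of $SN$. Then a subsequence converges there to a Legendrian integral cycle $T$ semicalibrated by $\Phi_\Theta$. Moreover $\|T_j\|\to\|T\|$ as measures, and the supports converge locally in the Hausdorff sense.
\end{lem}

\begin{proof}
The Federer-Fleming theorem gives the limit $T$. It annihilates multiples of the contact form because each $T_j$ does. For a test function $\phi\ge0$ we have
\[
T(\phi\Phi_\Theta)\le\|T\|(\phi)\le\liminf\|T_j\|(\phi)=\lim T_j(\phi\Phi_{\Theta_j})=T(\phi\Phi_\Theta).
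\]
So equality holds throughout. The convergence of the supports follows from the monotonicity formula.
\end{proof}

We also need an algebraic identity. On $\R^n_x\times\R^n_y$ put
\[
\beta=\sum_iy_i\,dx_i,\qquad\varpi=d\beta=\sum_idy_i\wedge dx_i,\qquad Y=\sum_iy_i\frac{\partial}{\partial y_i}.
\]

\begin{defn}
A monomial of type $(p,k)$ is a form $y^\alpha\,dy^I\wedge dx^{I'}$ with $|I|=p$ and $|\alpha|=k$.
\end{defn}

\begin{lem}\label{lem:algebra}
Let $\omega$ be a monomial $n$-form of type $(p,k)$. Then
\begin{equation}\label{eq:algebra}
(p+k)\,\omega=d(\iota_Y\omega)+\beta\wedge\gamma+\varpi\wedge\iota_Y\gamma,
\end{equation}
where $\gamma$ is a linear combination of monomial $(n-1)$-forms of type $(p,k-1)$. If $k=0$ or $p=n$, then $\gamma=0$.
\end{lem}

\begin{proof}
The Lefschetz map $\varpi\wedge:\Lambda^{n-1}\R^{2n}\to\Lambda^{n+1}\R^{2n}$ is an isomorphism. It raises the number of $dy$'s by one. The $(n+1)$-form $d\omega$ is a combination of monomials of type $(p+1,k-1)$, and it vanishes if $k=0$ or $p=n$. Hence $d\omega=\varpi\wedge\gamma$ with $\gamma$ as stated. The Lie derivative of $\omega$ along $Y$ is $(p+k)\omega$, and $\iota_Y\varpi=\beta$. Now \eqref{eq:algebra} is Cartan's formula.
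\end{proof}

\section{A cancellation inequality}\label{sec:cancel}

In this section we work in the jet space $\R^n_x\times\R_z\times\R^n_y$. Let $B\subset\R^n$ be an open ball and let $u:B\to\R$ be $\Lambda$-Lipschitz, with $\Lambda\geq1$. A test form is a smooth form whose support projects to a relatively compact subset of $B$.

\begin{defn}
A Legendrian cycle over $u$ is an $n$-current $T$ of finite mass and without boundary in $B\times\R\times\R^n$, such that
\[
\spt T\subset\{z=u(x),\ |y|\le\Lambda\},\qquad T\big((dz-\beta)\wedge\gamma\big)=0
\]
for all test $(n-1)$-forms $\gamma$. We write $\mass(T)$ for its mass, and $\mass_0(T)$ for the total variation of the measure $f\mapsto T(f\,dx_1\wedge\dots\wedge dx_n)$.
\end{defn}

The basic example is the jet graph $\{(x,u(x),Du(x))\}$ of a function $u\in C^2(\overline B)$. For it $\mass_0(T)=|B|$. For any Legendrian cycle and any test $(n-2)$-form $\gamma'$, applying $T$ to $d((dz-\beta)\wedge\gamma')$ gives
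\begin{equation}\label{eq:lagr}
T(\varpi\wedge\gamma')=0.
\end{equation}

\begin{theorem}\label{thm:cancel}
Let $\omega$ be a monomial $n$-form of type $(p,k)$. There are constants $C$ and $m$, depending only on $n,\Lambda,p,k$, with the following property. Let $T$ be a Legendrian cycle over $u$. Let $a\in C_0^\infty(B)$ satisfy $\|a\|_{C^p}\le Q$, where $Q\ge1$. Then for all $0<\epsilon\le1$,
\begin{equation}\label{eq:cancel}
|T(a\omega)|\le\epsilon\,\mass(T)+C\Big(\frac Q\epsilon\Big)^m\mass_0(T).
\end{equation}
\end{theorem}

\begin{proof}
We argue by induction on $2p+k$. If $p=0$, then $|T(a\omega)|\le Q\Lambda^k\mass_0(T)$.

Suppose that $p\ge1$. We multiply \eqref{eq:algebra} by $a$ and apply $T$. By \eqref{eq:lagr} and $\partial T=0$,
\begin{equation}\label{eq:step1}
(p+k)\,T(a\omega)=-T(da\wedge\iota_Y\omega)+T(\beta\wedge a\gamma).
\end{equation}
The form $da\wedge\iota_Y\omega$ is a sum of monomials of type $(p-1,k+1)$ multiplied by first derivatives of $a$. These coefficients have $C^{p-1}$ norm at most $Q$.

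For the last term of \eqref{eq:step1}, extend $u$ to a $\Lambda$-Lipschitz function on $\R^n$, and let $v$ be its mollification at a scale $\eta\le1$. Then
\[
|u-v|\le\Lambda\eta,\qquad\|Dv\|_{C^p}\le C\eta^{-p}.
\]
Since $T$ is Legendrian and has no boundary,
\begin{equation}\label{eq:step2}
T(\beta\wedge a\gamma)=T(dz\wedge a\gamma)=T(a\,dv\wedge\gamma)-T\big((z-v)\,d(a\gamma)\big).
\end{equation}
On the support of $T$ we have $|z-v|\le\Lambda\eta$ and $|d(a\gamma)|\le CQ$. We choose $\eta=\epsilon/(C'Q)$ with $C'$ large. Then the last term of \eqref{eq:step2} is at most $\frac\epsilon2\mass(T)$ in absolute value. The form $a\,dv\wedge\gamma$ is a sum of monomials of type $(p,k-1)$ multiplied by constant multiples of the functions $a\,\partial_iv$, and
\[
\|a\,\partial_iv\|_{C^p}\le CQ\eta^{-p}\le C(Q/\epsilon)^{p+1}.
\]

For both types $(p-1,k+1)$ and $(p,k-1)$, the number $2p+k$ has dropped by one. We apply the induction hypothesis to each of the boundedly many monomials, with $\epsilon$ replaced by a small fixed multiple of $\epsilon$. This gives \eqref{eq:cancel}.
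\end{proof}

We will also use the limiting case.

\begin{cor}\label{cor:unique}
A Legendrian cycle $T$ over a Lipschitz function with $\mass_0(T)=0$ is zero.
\end{cor}

\begin{proof}
Letting $\epsilon\to0$ in \eqref{eq:cancel}, we get $T(a\omega)=0$ for every monomial $\omega$ and every $a\in C^\infty_0(B)$. In an arbitrary test form we may replace $dz$ by $\beta$ and $z$ by $u(x)$ without changing the value of $T$. The new coefficients are continuous functions of $(x,y)$. After multiplication by a cutoff function of $x$, they are uniform limits on $\spt T$ of polynomials times that cutoff. Since $T$ has finite mass, $T=0$.
\end{proof}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:compact} and \ref{thm:general}}\label{sec:proofs}

Let $\Psi$ send $(x,z,y)$ to $(X,\nu)$, where $X=(x,z)$ and $\nu$ is the downward unit normal of the hyperplane $\{dz=y\cdot dx\}$ at $X$. This is a diffeomorphism from the jet space onto an open subset of the unit tangent bundle. It preserves the contact structure, and it maps the jet graph of $u$ onto the Gauss lift.

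\begin{proof}[Proof of Theorem \ref{thm:general}]
We may assume that $\Lambda\ge1$. Let $T$ be the jet graph of $u$, and let $\mu(r)$ be its mass over $B_r$. The map $\Psi$ is bi-Lipschitz on compact sets. So by \eqref{eq:lift} it is enough to bound $\mu(\rho)$. By \eqref{eq:lift} and \eqref{eq:almost}, the form $\sigma=\Psi^*\operatorname{Re}(e^{-i\vartheta}\Phi)$ satisfies
\begin{equation}\label{eq:coercive}
\sigma(\vec T)\ge c>0,
\end{equation}
where $c$ depends only on $n,R,g,\Lambda,\delta$.

Let $\sigma_u$ be obtained from $\sigma$ by replacing $dz$ by $\beta$ and $z$ by $u(x)$. Then $\sigma_u(\vec T)=\sigma(\vec T)$. As $u$ varies, the coefficients of $\sigma_u$ form a bounded equicontinuous family of functions on $\{|x|\le R,\ |y|\le\Lambda\}$. By the theorems of Arzel\`a-Ascoli and Weierstrass, there is a finite list of $n$-forms with polynomial coefficients in $(x,y)$, depending only on the data, such that one form $P$ of the list satisfies $|\sigma_u-P|\le c/2$ on this set. By \eqref{eq:coercive}, $P(\vec T)\ge c/2$.

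Put $\rho'=(\rho+R)/2$ and let $\rho\le r<s\le\rho'$. Choose $\phi\in C_0^\infty(B_s)$ with $0\le\phi\le1$, $\phi=1$ on $B_r$, and $\|\phi\|_{C^n}\le C(s-r)^{-n}$. We apply Theorem \ref{thm:cancel} over $B_s$ to each term of $\phi P$, with a fixed small $\epsilon$. Since $\mass_0(T)\le|B_R|$, we get
\[
\frac c2\,\mu(r)\le T(\phi P)\le\frac c4\,\mu(s)+C(s-r)^{-m}
\]
for a new exponent $m$. That is,
\begin{equation}\label{eq:iterate}
\mu(r)\le\tfrac12\,\mu(s)+C(s-r)^{-m}.
\end{equation}
Fix $\tau\in(0,1)$ with $\tau^m>\frac12$, and put $r_l=\rho'-(\rho'-\rho)\tau^l$. Iterating \eqref{eq:iterate} along these radii gives
\[
\mu(\rho)\le2^{-l}\mu(\rho')+C\sum_{i\ge0}(2\tau^m)^{-i}.
\]
Since $u\in C^2(\overline{B_{\rho'}})$, $\mu(\rho')$ is finite. We let $l\to\infty$.
\end{proof}

By Theorem \ref{thm:gradient} below, a solution with $|u|\le L$ has a gradient bound on each smaller ball. So \eqref{eq:total} follows from Theorem \ref{thm:general} with $\vartheta=\Theta$ and $\delta=\frac\pi2$.

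\begin{proof}[Proof of Theorem \ref{thm:compact}]
By the gradient estimate, \eqref{eq:total} and Lemma \ref{lem:limit}, we may pass to a subsequence such that $\Theta_j\to\Theta$, $u_j\to u$ locally uniformly, and the Gauss lifts $T_j$ converge to a semicalibrated cycle $T$ over $B_R$. Let $\pi(X,\nu)=x$. Over a compact subset of $B_R$, all the supports lie in a fixed compact subset of the image of $\Psi$. Thus $\pi$ is proper on $\spt T$, the push-forward $\pi_\#T$ is the ball $B_R$ with multiplicity one, and $\Psi^{-1}_\#T$ is a Legendrian cycle over $u$ on each smaller ball.

By (F1), $\Reg T$ is an analytic submanifold. Let $\mathscr J=(dx_1\wedge\dots\wedge dx_n)(\vec T)$ be the Jacobian of $\pi$ on it. We have $\mathscr J\ge0$, because this holds for each $T_j$.

\medskip
\textbf{Step 1.} We show that $\mathscr J$ does not vanish identically on any component $\mathscr C$ of $\Reg T$. The boundary of $T\res\mathscr C$ is a locally flat $(n-1)$-chain supported in $\Sing T$. By (F2), $\mathscr H^{n-1}(\Sing T)=0$. So this boundary is zero \cite[4.1.20]{Federer}, and $T\res\mathscr C$ gives a Legendrian cycle over $u$ on each smaller ball. If $\mathscr J\equiv0$ on $\mathscr C$, then Corollary \ref{cor:unique} gives $T\res\mathscr C=0$, which is impossible.

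Therefore $Z=\{\mathscr J=0\}\subset\Reg T$ is an analytic set of dimension at most $n-1$. It is a countable union of analytic submanifolds $Z_l$ of dimension at most $n-1$, on each of which $\pi$ has constant rank. We define
\[
S=\pi(Z\cup\Sing T).
\]
This set is relatively closed and has Hausdorff dimension at most $n-1$.

\medskip
\textbf{Step 2.} Let $x\notin S$. Near each point of $\spt T$ over $x$, the map $\pi$ is an orientation preserving diffeomorphism of $\spt T$ onto a neighborhood of $x$. The multiplicities of these points add up to one. So there is exactly one such point $q$, and its multiplicity is one.

By the convergence of the supports, the lifts $T_j$ over a small ball around $x$ lie in a small neighborhood of $q$. By the convergence of the masses and Allard's theorem, they are there graphs over the tangent plane of $T$ at $q$, with uniform $C^{1,\alpha}$ bounds, and they converge in $C^1$. Since $\mathscr J(q)>0$, the functions $u_j$ are bounded in $C^{2,\alpha}$ near $x$. Schauder estimates and the analyticity of \eqref{eq:SLC} give (1).

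\medskip
\textbf{Step 3.} The set $Z\cup\Sing T$ has $\|T\|$-measure zero. On the rest of $\spt T$ the map $\pi$ is a local diffeomorphism, and $S$ has Lebesgue measure zero. Hence $\|T\|(\pi^{-1}S)=0$. Let $f_j=V_jW_j$ be the density of the total curvature of $u_j$, and let $f=VW$ be that of $u$ on $B_R\setminus S$. Then
\[
f_j\,dx=\pi_\#\|T_j\|\to\pi_\#\|T\|=f\,dx
\]
as measures. Also $f_j\to f$ almost everywhere by Step 2, and $f_j\geq0$. It follows that $f_j\to f$ in $L^1_{loc}$. Locally $|D^2u_j|\le Cf_j$. So Vitali's theorem shows that $D^2u_j$ converges in $L^1_{loc}$, and this proves (2).

\medskip
\textbf{Step 4.} For $x\in B_R$ let $F_x=\spt T\cap\pi^{-1}(x)$. We claim that this compact set is connected. Otherwise it is covered by two disjoint open sets, both of which meet it. For small $r$ and large $j$, the lift $T_j$ over $B_r(x)$ lies in their union and meets both. But this lift is connected.

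Suppose that $F_x$ is a single point $\Psi(x,u(x),y)$. Given $\epsilon>0$, we have $|Du_j-y|\le\epsilon$ on a fixed ball around $x$ for large $j$. So $u$ is differentiable at $x$, and $Du$ is continuous at $x$.

Suppose that $F_x$ is not a single point and $x\notin\pi(\Sing T)$. A point with $\mathscr J>0$ is isolated in $F_x$, so $F_x\subset Z$. Since $F_x$ is uncountable, it meets some $Z_l$ in an uncountable set. Then $\pi$ is not an immersion on $Z_l$, and its rank there is at most $n-2$. The images of all such $Z_l$, together with $\pi(\Sing T)$, form a set of dimension at most $n-2$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Only \eqref{eq:partial} remains. If it fails for some $\epsilon$, there are solutions $u_j$ with $|u_j|\le L$ such that the set $\{x\in B_\rho:|\kappa(x)|>j\}$ has no finite cover by balls with $\sum r_k^{\,n-1+\epsilon}\le\epsilon$. We apply Theorem \ref{thm:compact}. The compact set $S\cap\overline{B_\rho}$ has such a cover by open balls. On the rest of $\overline{B_\rho}$ the subsequence converges smoothly, so its curvatures are bounded there. This is a contradiction.
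\end{proof}

\section{Proof of Theorem \ref{thm:universal}}\label{sec:universal}

In this section constants depend only on $N$, $K$ and $\Theta$. We enlarge $K$ slightly whenever this is needed. Put $\delta=\Theta-\frac{(n-2)\pi}{2}>0$. The equation gives $\theta_k>\delta-\frac\pi2$ for every $k$. So every tangent plane of $\Sigma$ has the form
\begin{equation}\label{eq:planes}
\operatorname{span}\{e^{i\theta_k}e_k\}_{k=1}^n,\qquad\delta-\frac\pi2\le\theta_k\le\frac\pi2,\qquad\sum_k\theta_k=\Theta,
\end{equation}
with $e_1,\dots,e_n$ an orthonormal basis of $\nu^\perp$. This condition is closed under limits. A Lagrangian plane determines its angles modulo $\pi$, so a plane of the form \eqref{eq:planes} determines the $\theta_k$ up to order.

\begin{lem}\label{lem:liftbound}
The second fundamental form $\mathscr B$ of $\Sigma$ in $SN$ and all its derivatives are bounded over $K$.
\end{lem}

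\begin{proof}
Fix $r_*>0$ such that the closed $r_*$-neighborhood of $K$ is compact. Put $d=(r_*-\dist(X,K))_+$, which is $1$-Lipschitz on $\Sigma$. Suppose that the maxima of $d\,|\mathscr B|$ tend to infinity along a sequence $\Sigma_j$, and that they are attained at points $q_j\to q$.

We rescale the metric by $|\mathscr B|(q_j)$ around $q_j$. Then $|\mathscr B|\le2$ on intrinsic balls whose radii tend to infinity. By (F1), a subsequence converges smoothly to a complete connected immersed submanifold $\Gamma$ of $T_qSN$ with $|\mathscr B|(0)=1$. It is tangent to the constant hyperplane $\xi_q$. So it lies in $\xi_q=\C^n$, and its tangent planes satisfy \eqref{eq:planes}.

Now rotate $\Gamma$ by $e^{-i\delta/2n}$. Its angles then lie in a compact subinterval of $(-\frac\pi2,\frac\pi2)$, and their sum is $\frac{(n-2)\pi}{2}+\frac\delta2$. The projection to $\R^n$ is a local diffeomorphism whose differential has bounded inverse. By completeness it is a covering, hence a diffeomorphism. So the rotated submanifold is the gradient graph of an entire smooth solution of the special Lagrangian equation with phase larger than $\frac{(n-2)\pi}{2}$. By Yuan's theorem \cite{Yuan}, every such solution is a quadratic polynomial. This contradicts $|\mathscr B|(0)=1$. The higher derivatives are bounded by Schauder estimates.
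\end{proof}

Hence there is $r_0>0$ such that the intrinsic balls of radius $r_0$ in the lifts $\Sigma$, centered over $K$, are graphs with uniform bounds in every $C^k$ norm. Let $\mathscr D$ be the closure of this family of discs in $C^\infty$. It is compact. Every disc in $\mathscr D$ is Legendrian, is semicalibrated, and satisfies \eqref{eq:planes}. On such a disc let
\[
J=\prod_k\cos\theta_k
\]
be the Jacobian of the projection to $N$. It is a smooth function, and it equals $1/V$ on $\Sigma$. The next lemma has no counterpart for the special Lagrangian equation in $\C^n$. It uses the fact that the fibers of $SN$ are spheres.

\begin{lem}\label{lem:nondeg}
The function $J$ does not vanish on any open subset of a disc in $\mathscr D$.
\end{lem}

\begin{proof}
Suppose that it does. On a smaller open set the projection to $N$ has constant rank $m\le n-1$, and its image is an $m$-dimensional submanifold $P$. Since the disc is Legendrian, this open set lies in the unit normal bundle of $P$. That bundle has dimension $n$, so the set is open in it.

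Let $A_\nu$ be the shape operator of $P$ in the direction $\nu$. The tangent plane of the unit normal bundle at $\nu$ has $n-m$ angles equal to $\frac\pi2$. Its other angles are the arctangents of the eigenvalues of $A_\nu$. By \eqref{eq:planes},
\begin{equation}\label{eq:fibre}
\tr\arctan A_\nu=\Theta-\frac{(n-m)\pi}{2}
\end{equation}
for all $\nu$ in an open subset of a normal sphere $\mathbb S^{n-m}$. This sphere is connected. Since $A_\nu$ is linear in $\nu$, the left side of \eqref{eq:fibre} is analytic and odd in $\nu$. So it is constant on the whole sphere, and the constant is zero. Then $\Theta$ is a multiple of $\frac\pi2$, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
By Lemma \ref{lem:nondeg} and the compactness of $\mathscr D$, every $r_0$-ball of $\Sigma$ contains a ball of definite radius on which $J\ge c>0$. Its projection contains an intrinsic ball of $M$ of a fixed radius $r_1$, on which the second fundamental form of $M$ and all its derivatives are bounded. We call such a ball a good disc.

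\medskip
\textbf{Step 1.} Suppose that \eqref{eq:universal} fails along a sequence $M_j=\partial\Omega_j$. By Lemma \ref{lem:liftbound}, intrinsic balls of radius $2r_0$ in $\Sigma_j$ have bounded volume. So the maximal number of disjoint $r_0$-balls centered over $K$ tends to infinity. The projection $\Sigma_j\to M_j$ is a bijection. Hence the number of pairwise disjoint good discs in $M_j$ tends to infinity.

The good discs, together with their outer normals, form a precompact family. So along a subsequence there are two disjoint good discs in $M_j$ which converge smoothly to the same oriented disc $D$. This disc satisfies \eqref{eq:SLC}.

Take Fermi coordinates $(s,t)$, where $s$ are normal coordinates at the center of $D$ and $t$ is the signed distance to $D$ in the direction of $\nu$. Over a small ball $\{|s|\le s_0\}$ the two discs are graphs
\[
t=f_j(s)\quad\text{and}\quad t=g_j(s),\qquad f_j<g_j,\qquad f_j,g_j\to0.
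\]
On both graphs the outer normal points towards increasing $t$. Thus the points just above the lower graph are not in $\Omega_j$, and the points just below the upper graph are in $\Omega_j$. Therefore
\[
E_j=\{|s|\le s_0,\ f_j(s)\le t<g_j(s)\}\setminus\Omega_j
\]
is compact and contains the lower graph.

Fix $b>0$, and let $t-b|s|^2$ attain its maximum $c_j$ over $E_j$ at $X_j$. Since $f_j,g_j\to0$, the points $X_j$ converge to the center of $D$. They lie strictly between the two graphs. Near $X_j$, the region $\{t-b|s|^2>c_j\}$ is contained in $\Omega_j$, while $X_j\notin\Omega_j$. So $X_j\in M_j$, and this region touches $M_j$ from the inside at $X_j$. Hence the shape operator of $M_j$ at $X_j$ is at most that of the boundary of the region. The latter converges to $-A_D+2bI$, where $A_D$ is the shape operator of $D$ at its center. We obtain
\[
\Theta\le\tr\arctan(-A_D+2bI).
\]
Letting $b\to0$ gives $\Theta\le-\Theta$. Since $\Theta>0$, this is a contradiction, and \eqref{eq:universal} is proved.

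\medskip
\textbf{Step 2.} Suppose that the metric is analytic. By (F1) and Lemma \ref{lem:nondeg}, on each disc in $\mathscr D$ the function $J$ is analytic and not identically zero. So at every point some derivative $\partial_e^kJ$, with $k\ge0$ and $e$ a direction in the graph coordinates, is nonzero. By the compactness of $\mathscr D$ there are $k_0\geq1$ and $c>0$ with the following property. Each concentric half disc is covered by boundedly many coordinate balls, on each of which $|\partial^k_eJ|\ge c$ for some $e$ and some $k\le k_0$.

If $|f^{(k)}|\ge c$ on an interval and $k\ge1$, then the set $\{|f|\le\tau\}$ has length at most $C_k(\tau/c)^{1/k}$. We apply this on the lines parallel to $e$. It follows that $\{J\le\tau\}$ has volume at most $C\tau^{1/k_0}$ in each half disc. By Step 1, boundedly many half discs cover the part $\Sigma_K$ of $\Sigma$ over $K$. So for $\epsilon<1/k_0$,
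\[
\int_{M\cap K}V^{1+\epsilon}\,dA=\int_{\Sigma_K}J^{-\epsilon}\,d\Sigma\le C.
\]

\medskip
\textbf{Step 3.} Let $N$ be closed and take $K=N$. By Lemma \ref{lem:liftbound} and Step 1, the closed manifolds $\Sigma$ have bounded sectional curvature, injectivity radius bounded below, and bounded volume. So the number and the diameters of their components are bounded. By Cheeger's theorem \cite{Cheeger} they have finitely many diffeomorphism types. Finally, $M$ is diffeomorphic to $\Sigma$.
\end{proof}

\section{Discussion of sharpness}\label{sec:examples}

We first show that the dimension $n-1$ in Theorems \ref{thm:main} and \ref{thm:compact} cannot be lowered. For $n=2$ the following examples are those of \cite{QT,Wu}.

\begin{lem}\label{lem:example}
Let $-\frac{(n-2)\pi}{2}<\Theta<\frac\pi2$. Over some ball there is a sequence of smooth solutions of \eqref{eq:SLC}, bounded in $C^1$, whose limit has unbounded curvature along an $(n-1)$-dimensional submanifold. The curvature of the limit is not in $L^{3/2}$.
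\end{lem}

\begin{proof}
Consider a hypersurface of revolution $X=(r(\varphi)\omega,s(\varphi))$, $\omega\in\mathbb S^{n-1}$, with normal $\nu=(-\omega\cos\varphi,\sin\varphi)$ and
\[
r'=\ell\sin\varphi,\qquad s'=\ell\cos\varphi.
\]
If $\ell>0$, its principal curvatures are $1/\ell$ once and $-\cos\varphi/r$ with multiplicity $n-1$. So \eqref{eq:SLC} becomes
\[
\ell=\cot\Big(\Theta+(n-1)\arctan\frac{\cos\varphi}{r}\Big).
\]
Define $r_0>0$ by $\Theta+(n-1)\arctan(1/r_0)=\frac\pi2$. The resulting system for $(r,s)$ is smooth near $(\varphi,r)=(0,r_0)$. We solve it with $r(0)=r_0+\tau$ and $s(0)=0$, on a fixed interval $|\varphi|\le\varphi_0$, for small $\tau\ge0$.

For $\tau>0$ we have $r\ge r(0)$ as long as $\ell\ge0$. So $\cos\varphi/r<1/r_0$ and $\ell>0$ on the whole interval, and the hypersurface is smooth. For $\tau=0$ we have $\ell=c\varphi^2+O(\varphi^4)$ with $c>0$. Hence $s$ is comparable to $\varphi^3$, and $1/\ell$ is comparable to $|s|^{-2/3}$. Near a point of the sphere $\{\varphi=0\}$, all these hypersurfaces are graphs of bounded slope over a fixed ball. We let $\tau\to0$.
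\end{proof}

Replacing $u$ by $-u$ changes the sign of $\Theta$. So Lemma \ref{lem:example} covers every subcritical phase. For $n=2$ it also shows that $\epsilon<\frac12$ is necessary in Theorem \ref{thm:universal}.

In Theorem \ref{thm:general} one cannot take $\delta=0$. The functions $j^{-1}\sin(jx_1)$ are bounded in $C^1$ and have $|\sum\arctan\kappa_i|<\frac\pi2$, but their total curvature is unbounded.

In Theorem \ref{thm:universal} the hypersurface has to bound a domain, as one sees from the union of many vertical translates of one graph. Multiples of $\frac\pi2$ have to be excluded already for $n=2$. For $\Theta=0$, take a union of many parallel slabs. For $\Theta=\frac\pi2$, let $N=\{|x_3|<1\}\subset\R^3$. Take many disjoint translates of the solid of revolution whose radius is $\tau\cos t$, where $t$ is the arclength of the profile and $\tau$ is small. Each boundary has Gauss curvature one, and its total curvature over $\{|x_3|\le\frac12\}$ is bounded below independently of $\tau$.

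\section{Gradient estimates}\label{sec:gradient}

The gradient estimate for all constant phases is due to Qiu-Zhou \cite{QZ}. We need it on arbitrary balls and uniformly in $\Theta$. For completeness we give a short proof of this form by Korevaar's method \cite{Korevaar}.

\begin{theorem}\label{thm:gradient}
Let $u$ be a smooth solution of \eqref{eq:SLC} over $\overline{B_r(x_0)}\subset\R^n$ with $|u|\le L$. Then
\[
|Du(x_0)|\le C(n,r,L).
\]
\end{theorem}

\begin{proof}
We may assume that $L\ge1$. Let $E$ be the vertical unit vector, and let $w=-\langle\nu,E\rangle=1/W$. In a principal frame put $E_i=\langle e_i,E\rangle$, $c_i=(1+\kappa_i^2)^{-1}$ and $\mathscr L=\sum_ic_i\nabla_{ii}$. Differentiating \eqref{eq:SLC} and using the Codazzi equation, we get
\[
w_i=-\kappa_iE_i,\qquad\mathscr Lw=-w\sum_ic_i\kappa_i^2\le0,\qquad\mathscr LX=-\sum_ic_i\kappa_i\,\nu.
\]
Consider
\[
\phi=1-\frac{|x-x_0|^2}{r^2}+\frac{u-L}{4L},\qquad\eta=e^{\lambda\phi}-1.
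\]
Then $\phi\le1$, $\phi(x_0)\ge\frac12$, and $\phi\le0$ on $\partial B_r(x_0)$. Also $|\nabla\phi|+|\mathscr L\phi|\le C_1(n,r)$. We fix $\lambda>128n^2L^2C_1$.

The function $\eta/w$ has a positive maximum at an interior point. At this point $\eta_i=-\eta\kappa_iE_i/w$ and $\mathscr L\eta\le\eta\,\mathscr Lw/w\le0$. The second relation gives
\begin{equation}\label{eq:korevaar}
\lambda\sum_ic_i\phi_i^2\le C_1.
\end{equation}
The tangential part of $E$ is $E+w\nu$. Hence
\[
\sum_i\phi_iE_i\ge\frac{1-w^2}{4L}-\frac{2w}{r}\ge\frac1{8L},
\]
provided that $w\le w_0(r,L)$. If $w>w_0$, then $\eta/w\le e^\lambda/w_0$. Otherwise there is an index $i$ with $\phi_iE_i\ge(8nL)^{-1}$. For this index $|\phi_i|\ge(8nL)^{-1}$ and $|E_i|\ge(8nLC_1)^{-1}$. Therefore
\[
|\kappa_i|=\frac{w\,|\eta_i|}{\eta\,|E_i|}\le8nLC_1^2\,\lambda e^\lambda\,\frac w\eta.
\]
If $|\kappa_i|\le1$, then $c_i\ge\frac12$, and \eqref{eq:korevaar} contradicts the choice of $\lambda$. So $|\kappa_i|>1$, which bounds $\eta/w$ at its maximum point. Since $\eta(x_0)\ge e^{\lambda/2}-1$, we obtain the bound for $W(x_0)$.
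\end{proof}

\end{document}
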